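\documentclass[notitlepage,leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\pa}{\partial}
\newcommand{\be}{\mathbf{e}}
\newcommand{\step}[1]{\par\medskip\noindent{\bf Step #1.}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Stable solutions for clamped problems]{Stable solutions for clamped polyharmonic problems in general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^N$ be any smooth bounded domain and let $f$ be any nonnegative, nondecreasing $C^1$ function. We prove that stable solutions of $(-\Delta)^mu=f(u)$ with homogeneous Dirichlet conditions satisfy
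\[
\|u\|_{C^\sigma(\ov\Omega)}\le C\|u^+\|_{L^1(\Omega)},
\]
with $C$ independent of $f$, in the optimal range of dimensions for each order $m$. For the clamped plate this range is $N\le12$. In this range extremal solutions are classical for all convex superlinear nonlinearities, whether or not the Green function of $\Omega$ is positive. The main tool is a boundary estimate that takes the place of the moving plane method. It holds in all dimensions and uses neither stability nor convexity of the domain.
\end{abstract}

\maketitle

\section{Introduction}

We consider the problem of order $2m$
\begin{equation}\label{main}
\left\{
\begin{aligned}
(-\Delta)^m u&=f(u) &&\text{in }\Omega\\
u=\frac{\pa u}{\pa n}=\dots=\frac{\pa^{m-1}u}{\pa n^{m-1}}&=0&&\text{on }\pa\Omega,
\end{aligned}
\right.
\end{equation}
where $m\ge1$ is an integer, $\Omega$ is a smooth bounded domain in $\R^N$, $N\ge2$, and $n$ is the outer normal. Throughout the paper
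\begin{equation}\label{hypf}
f\in C^1(\R),\qquad f\ge0,\qquad f'\ge0 .
\end{equation}
Solutions belong to $C^{2m}(\ov\Omega)$ and may change sign. A solution is \emph{stable} if
\begin{equation}\label{stab}
\int_\Omega f'(u)\varphi^2\le\int_\Omega\varphi\,(-\Delta)^m\varphi\qquad\forall\varphi\in C_0^\infty(\Omega).
\end{equation}

For $m=1$ the regularity of stable and extremal solutions was the subject of well known questions of Brezis and V\'azquez \cite{Br,BV}. Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} obtained a H\"older estimate up to the boundary for $N\le9$ and convex $f$. Convexity was recently removed in \cite{BRC}.

For $m=2$, D\'avila, Dupaigne, Guerra and Montenegro \cite{DDGM} proved that the extremal solution of the clamped problem in the ball, with $f(u)=\lambda e^u$, is smooth exactly when $N\le12$. Later work on general domains has mostly dealt with Navier conditions, under which the equation is a cooperative second order system. In that setting regularity holds for convex superlinear $f$ if $N\le5$ \cite{CEG}, and for the exponential if $N\le12$ \cite{DGGW}. With Dirichlet conditions the Green function may change sign \cite{GGS}, so that sub- and supersolutions and moving planes are both lost. This obstacle is discussed in \cite{CG}. We know of no published regularity theorem for \eqref{main} with $m\ge2$, a general domain and a general supercritical $f$.

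The expected critical dimension comes from the logarithmic solution. If $N>2m$, then $(-\Delta)^m(-2m\log|x|)=\Lambda_N|x|^{-2m}$, and the best constant in Rellich's inequality of order $m$ is $H_N$, where
\[
\Lambda_N=2^m m!\prod_{k=1}^m(N-2k),\qquad H_N=\prod_{k=0}^{m-1}\Big(\frac{N-2m}2+2k\Big)^2 .
\]
Setting $a=(N-2m)/2$ we have
\begin{equation}\label{ratio}
\frac{\Lambda_N}{H_N}=\frac{4m}{a}\prod_{k=1}^{m-1}\Big(1-\frac{a^2}{(a+2k)^2}\Big),
\end{equation}
which decreases from $+\infty$ to $0$ as $a$ increases. Let $N_m$ be the real value of $N$ at which this ratio equals $1$. Then $N_m>2m+1$. For $m=1,2,3,4$ the condition $N<N_m$ reads $N\le9$, $N\le12$, $N\le14$ and $N\le17$ respectively. Our main result is

\begin{thm}\label{t1}
Let $N<N_m$. There are $\sigma=\sigma(m,N)\in(0,1)$ and $C=C(m,\Omega)$ such that, for every $f$ satisfying \eqref{hypf}, every stable solution of \eqref{main} satisfies
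\begin{equation}\label{est}
\|u\|_{C^\sigma(\ov\Omega)}\le C\|u^+\|_{L^1(\Omega)} .
\end{equation}
\end{thm}

The restriction on the dimension is sharp for every $m$.

\begin{pro}\label{sharp}
If $N\ge N_m$ and $\Omega$ is the unit ball, there are functions $f_j$ satisfying \eqref{hypf} and corresponding stable solutions $u_j$ that are bounded in $L^1(\Omega)$ and unbounded in $L^\infty(\Omega)$.
\end{pro}

Next we replace $f$ by $\lambda f$. Minimal solutions are not available in a general domain, so we define the extremal parameter $\lambda^*$ as the supremum of those $\lambda\geq 0$ for which a stable solution exists. In the ball this is the usual extremal parameter.

\begin{thm}\label{t2}
Let $N<N_m$. Assume in addition that $f$ is convex, $f(0)>0$ and $f(t)/t\to\infty$ as $t\to+\infty$. The set of pairs $(\lambda,u)$, where $\lambda\ge0$ and $u$ is a stable solution of \eqref{main} with nonlinearity $\lambda f$, is compact in $\R\times C^{2m}(\ov\Omega)$. Moreover $0<\lambda^*<\infty$, and there is a classical stable solution $u^*$ for $\lambda=\lambda^*$. The first Dirichlet eigenvalue of $(-\Delta)^m-\lambda^*f'(u^*)$ is zero.
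\end{thm}

Thus the regularity theorem of \cite{DDGM} holds for all smooth domains and all convex superlinear nonlinearities, and has an analogue of every order.

The main difficulty in Theorem~\ref{t1} is at the boundary. We overcome it by showing that, for any solution, an interior estimate implies a boundary estimate. Write $d(x)=\operatorname{dist}(x,\pa\Omega)$ and $\Omega_\delta=\{x\in\Omega: d(x)<\delta\}$.

\begin{thm}\label{t3}
Let $m\ge1$, $N\ge2$ and $K\ge1$. There are $\delta,C>0$, depending only on $m$, $\Omega$ and $K$, with the following property. If $f$ satisfies \eqref{hypf} and $u$ is a solution of \eqref{main}, not necessarily stable, such that
\begin{equation}\label{H}
|u(x)|\le K\fint_{B_{d(x)/2}(x)}|u|\qquad\forall x\in\Omega,
\end{equation}
then
\[
\|u\|_{L^\infty(\Omega)}+\|f(u)\|_{L^\infty(\Omega_\delta)}\le C\|u^+\|_{L^1(\Omega)} .
\]
\end{thm}

This plays the role that moving planes have in the second order a priori estimates of de~Figueiredo, Lions and Nussbaum \cite{FLN}. Condition \eqref{H} is automatic when $N<2m$, for instance for the clamped plate in two and three dimensions. In that case we obtain a bound for all solutions, with no upper restriction on the growth of $f$.

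\begin{cor}\label{low}
Let $N<2m$ and assume that $f(t)/t\to\infty$ as $t\to+\infty$. Then the set of all solutions of \eqref{main} is bounded in $L^\infty(\Omega)$.
\end{cor}

\begin{rem}
We make no claim about the boundary behavior of stable solutions when $N\ge N_m$. Nor do we claim that, in a general domain, there are no unstable solutions for $\lambda>\lambda^*$.
\end{rem}

To prove Theorem~\ref{t3} we blow up at the boundary, which leads to a half space, where the Green function is positive. The nonlinearity is not controlled in this process, and the limit of $f(u)$ is only a measure. We therefore avoid reflecting the solution. Instead we cut each superlevel set of $u$ into parallel segments and use the fact that $u$ takes the same value at the two ends of each segment. This idea comes from Brock's continuous Steiner symmetrization \cite{Bro}, in the form used by Carrillo, Hittmeir, Volzone and Yao \cite{CHVY}. We combine it with a quantitative version of the reflection inequalities of Berchio, Gazzola and Weth \cite{BGW}; see also Reichel and Weth \cite{RW}. The new point is a weight on the segments which localizes the argument. The error it produces is absorbed by means of \eqref{H}.

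For stable solutions, \eqref{H} follows from an interior estimate, which we prove in full. As in \cite{CC,CFRS}, it is based on $x\cdot\nabla u$ multiplied by a power of $|x|$. We use this function in the dual, or Birman--Schwinger, form of \eqref{stab}. Mellin symbols and Morrey decay of $f(u)$ are also used by Xiao \cite{X}, who proves the optimal interior estimate for $(-\Delta)^s$ with $0<s<1$ and convex $f$.

Section~\ref{s-green} contains the inequalities for the Green function, and Theorem~\ref{t3} is proved in Section~\ref{s-bdry}. The interior estimate and Theorem~\ref{t1} occupy Section~\ref{s-int}. Proposition~\ref{sharp} is proved in Section~\ref{s-sharp}, and Theorem~\ref{t2} and Corollary~\ref{low} in Section~\ref{s-last}.

\bigskip\noindent{\bf Notation.}
\begin{itemize}
\item $L=(-\Delta)^m$ and $\beta=m-\frac14$.
\item $\R^N_+=\{x_N>0\}$, $B_R^+=B_R\cap\R^N_+$, $\be=(0,\dots,0,1)$, and $\bar y$ is the reflection of $y$ in $\pa\R^N_+$.
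\item We use the interior and boundary $L^p$ and Schauder estimates for $L$ \cite{ADN,GGS} without further comment. We also use the following consequence of testing the equation with a cut-off function: if $Lu=\mu\ge0$ in $B_R$, then
\begin{equation}\label{mass}
\mu(B_{\theta R})\le C_\theta R^{N-2m}\fint_{B_R}|u|,\qquad 0<\theta<1 .
\end{equation}
\end{itemize}

\section{Inequalities for Boggio's function}\label{s-green}

By Boggio's formula (see \cite{GGS,RW}), the Dirichlet Green function of $L$ in $\R^N_+$ is
\[
G(x,y)=g(|x-y|^2,x_Ny_N),\qquad g(\rho,\zeta)=\kappa\int_0^\zeta\frac{z^{m-1}\,dz}{(\rho+4z)^{N/2}},
\]
with $\kappa=\kappa(m,N)>0$. Both $g$ and $g_\zeta$ are positive and decreasing in $\rho$, and $|\rho g_\rho|\le\frac N2g$. Put
\[
p(x,y)=\frac{x_N^{m-1}y_N^m}{|x-\bar y|^N}.
\]
Since $|x-\bar y|^2=|x-y|^2+4x_Ny_N$, we have for every unit vector $\xi$
\begin{equation}\label{dG}
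\xi\cdot\nabla_xG=2g_\rho\,\xi\cdot(x-y)+\kappa\xi_N\,p(x,y),\qquad |2g_\rho\,\xi\cdot(x-y)|\le\frac{N\,G}{|x-y|}.
\end{equation}
For a measure $\mu\geq0$ we write $G\mu(x)=\int G(x,y)\,d\mu(y)$ and $P\mu(x)=\int p(x,y)\,d\mu(y)$.

\begin{lem}\label{basic}
\
\begin{itemize}
\item[a)] There is $C_1=C_1(m,N)$ such that $\fint_{B_{x_N/2}(x)}G(z,y)\,dz\le C_1x_N\,p(x,y)$.
\item[b)] Let $R\ge1$ and $x\in \R^N_+$ with $|x|\le R$. Then $|\nabla_xG|+p$ is at most $C_R|x-y|^{\frac12-N}$ if $|y|\le2R$, and at most $C_R\,y_N^m|y|^{-N}$ if $|y|\ge2R$.
\end{itemize}
\end{lem}

\begin{proof}
The formula for $g$ gives
\[
g\le C\zeta^m\rho^{-N/2}\qquad\text{and}\qquad g\le C\zeta^{m-\frac34}\rho^{\frac34-\frac N2}.
\]
If $|x-y|\ge\frac34x_N$, then $|z-y|\ge|x-\bar y|/12$ for $z\in B_{x_N/2}(x)$, and the first bound yields a). Otherwise $y_N$ and $|x-\bar y|$ are comparable to $x_N$, and the second bound yields a). Part b) follows from the same two bounds and \eqref{dG}.
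\end{proof}

\begin{lem}\label{linear}
If $Lw=0$ in $\R^N_+$ and $\fint_{B_{x_N/2}(x)}|w|\le Cx_N^\beta$ for all $x\in\R^N_+$, then $w\equiv0$.
\end{lem}

\begin{proof}
Interior estimates give $|D^kw|\le Cx_N^{\beta-k}$ for $0\le k\le m$. Since $\beta>m-\frac12$, the functions $R^{-\beta}w(R\,\cdot)$ are bounded in $H^m(B_1^+)$ and have zero Dirichlet data on $\{x_N=0\}$. By boundary regularity, $|D^mw|\le CR^{\beta-m}$ in $B^+_{R/2}$. Letting $R\to\infty$, we see that $w$ is a polynomial of degree less than $m$. As $|w|\le Cx_N^\beta$, it vanishes.
\end{proof}

Fix $0<\eps\le\frac12$ and a unit vector $\xi$ with $|\xi-\be|\le\eps/4$. By a \emph{segment} we mean a bounded open segment $I=(x^-,x^+)$, with closure in $\R^N_+$, such that $x^+-x^-$ is a positive multiple of $\xi$. Its midpoint is denoted by $c_I$. Since $\xi_N\ge\frac12$,
\begin{equation}\label{foot}
|x-x^-|\le2x_N\qquad\forall x\in I .
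\end{equation}
For segments $I$, $J$ lying on different lines we set, integrating with respect to length in $x\in I$ and $y\in J$,
\[
\Phi(I,J)=\int_I\!\int_J\xi\cdot\nabla_xG(x,y),\qquad \mathcal P(I,J)=\int_I\!\int_Jp(x,y).
\]
The first term in \eqref{dG} is antisymmetric in $(x,y)$. Hence
\begin{equation}\label{sym}
\Phi(I,J)+\Phi(J,I)=\kappa\xi_N\big(\mathcal P(I,J)+\mathcal P(J,I)\big).
\end{equation}

\begin{lem}\label{push}
There is $c_0=c_0(m,N)\in(0,\kappa/2]$ such that $\Phi(I,J)\ge c_0\mathcal P(I,J)$ whenever $c_J\cdot\xi\ge c_I\cdot\xi$.
\end{lem}

\begin{proof}
Let $I=(x^-,x^+)$, so that $\Phi(I,J)=\int_J\big(G(x^+,y)-G(x^-,y)\big)$. Define
\begin{align*}
A(z,y)&=g(|z-y|^2,x_N^+y_N)-g(|z-y|^2,x_N^-y_N)\\
&=\kappa\xi_N\int_I\frac{x_N^{m-1}y_N^m\,dx}{(|z-y|^2+4x_Ny_N)^{N/2}} .
\end{align*}
We claim that
\begin{equation}\label{A}
\begin{aligned}
A(x^-,y)&\ge c\int_Ip(x,y)\,dx&&\text{for all }y\in\R^N_+,\\
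A(x^+,y)&\ge c\int_Ip(x,y)\,dx&&\text{if }y\cdot\xi\ge c_I\cdot\xi .
\end{aligned}
\end{equation}
It suffices to bound $|x^\pm-y|$ by $C|x-\bar y|$ for $x\in I$. By \eqref{foot}, $|x^--y|\le|x-y|+2x_N\le3|x-\bar y|$. In the second case $|y-x^-|\ge|I|/2$. Either $x_N\ge|I|/8$, or else $|x-x^-|\le|I|/4$ and therefore $|x-y|\ge|I|/4$. In both cases $|I|\le8|x-\bar y|$, whence $|x^+-y|\le9|x-\bar y|$. This proves \eqref{A}.

Let $y\mapsto y^*$ be the reflection in the hyperplane $\{y\cdot\xi=c_I\cdot\xi\}$. It exchanges $x^-$ and $x^+$, and by hypothesis it maps the part of $J$ below the hyperplane into $J$. Let $y$ belong to this lower part. Then $y_N\le y_N^*$ and
\[
\rho_1:=|x^--y|^2=|x^+-y^*|^2\le\rho_2:=|x^--y^*|^2=|x^+-y|^2 .
\]
The joint contribution of $y$ and $y^*$ to $\Phi(I,J)$ is
\[
\int_{x_N^-y_N}^{x_N^+y_N^*}g_\zeta(\rho_1,\zeta)\,d\zeta-\int_{x_N^+y_N}^{x_N^-y_N^*}g_\zeta(\rho_2,\zeta)\,d\zeta .
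\]
The second integral is at most the integral of $g_\zeta(\rho_1,\cdot)$ over $[x_N^-y_N,x_N^-y_N^*]$. It is also at most the integral of the same function over $[x_N^+y_N,x_N^+y_N^*]$. So the joint contribution is at least $\max\{A(x^+,y^*),A(x^-,y)\}$.

The remaining points $y\in J$ lie above the hyperplane. For them $|x^+-y|\le|x^--y|$, and so $G(x^+,y)-G(x^-,y)\ge A(x^+,y)$. The lemma follows from \eqref{A}.
\end{proof}

We now introduce the weights. Let
\[
S(x)=1+x\cdot\xi+\eps|x-(x\cdot\xi)\xi|,\qquad S_I=S(c_I).
\]
From $|x\cdot\xi-x_N|\le\eps|x|/4$ we get $S(x)\ge1+\frac12x_N+\frac\eps2|x|$ in $\R^N_+$. For $x\in I$ we have $x_N\le2(c_I)_N$ and $|x|\le3|c_I|$. Therefore
\begin{equation}\label{loc}
x_N\le4S_I,\qquad|x|\le6S_I/\eps\qquad\forall x\in I .
\end{equation}
Given $q\ge1$ and $R>1$, set
\[
\eta_I=(S_I^{-q}-R^{-q})^+,\qquad\eta_I'=qS_I^{-q-1}\mathbf 1_{\{S_I<R\}} .
\]

\begin{lem}\label{pair}
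For all segments $I$, $J$ lying on different lines,
\[
\eta_I\Phi(I,J)+\eta_J\Phi(J,I)\ge c_0\big(\eta_I\mathcal P(I,J)+\eta_J\mathcal P(J,I)\big)-N\eps(\eta_I'+\eta_J')\int_I\!\int_JG .
\]
\end{lem}

\begin{proof}
We may assume $c_J\cdot\xi\ge c_I\cdot\xi$. If $\eta_I\ge\eta_J$, write the left hand side as
\[
(\eta_I-\eta_J)\Phi(I,J)+\eta_J\big(\Phi(I,J)+\Phi(J,I)\big)
\]
and apply Lemma~\ref{push} and \eqref{sym}.

Suppose $\eta_I<\eta_J$, and let $r$ be the distance between the two lines. Then $S_J<R$ and $0<S_I-S_J\le\eps r$, so that $\eta_J-\eta_I\le\eps r\eta_J'$. Since $|x-y|\ge r$ for $x\in I$, $y\in J$, formula \eqref{dG} gives
\[
\Phi(J,I)\ge\kappa\xi_N\mathcal P(J,I)-\frac Nr\int_I\!\int_JG .
\]
Write the left hand side as $\eta_I\big(\Phi(I,J)+\Phi(J,I)\big)+(\eta_J-\eta_I)\Phi(J,I)$ and use \eqref{sym}.
\end{proof}

\section{Estimates near the boundary: proof of Theorem~\ref{t3}}\label{s-bdry}

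The hypotheses are preserved by rigid motions, by dilations and by multiplication of $u$ by a positive constant, provided $f$ is changed accordingly. The main task is to prove
\begin{equation}\label{decay}
|u|\le C\,d^{\,\beta}\,\|u\|_{L^1(\Omega)}\qquad\text{in }\Omega,
\end{equation}
with $C=C(m,\Omega,K)$. We argue by contradiction. Step 1 produces a nonzero measure $\mu$ in the half space whose density tends to zero as $x_N\to\infty$. Step 2 shows that $\mu$ is nondecreasing along a cone of directions, and Step 3 that this is impossible. Step 4 deduces the theorem from \eqref{decay}.

\step{1} Suppose that $u_j$ are solutions satisfying \eqref{H}, with nonlinearities $f_j$, such that $\|u_j\|_{L^1}=1$ and $\sup|u_j|/d^\beta\to\infty$. Each supremum is attained at an interior point $x_j$, because $u_j=O(d^m)$. By \eqref{H} we have $|u_j|\le Cd^{-N}$, so $d(x_j)\to0$.

Use a similarity to send $x_j$ to $\be$ and a nearest boundary point to $0$, and divide by $|u_j(x_j)|$. We obtain domains $\Omega_j$ converging to $\R^N_+$, with distance functions $d_j\to x_N$ locally uniformly, and functions $v_j$ satisfying \eqref{H} in $\Omega_j$ and
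\[
Lv_j=\mu_j:=F_j(v_j),\qquad|v_j|\le d_j^{\,\beta},\qquad|v_j(\be)|=1 .
\]
Each $F_j$ satisfies \eqref{hypf}. By \eqref{mass}, the $\mu_j$ have locally bounded mass. Along a subsequence, $v_j\to v$ in $L^1_{loc}(\R^N_+)$ and $\mu_j$ converges weakly to a measure $\mu\ge0$. We have $Lv=\mu$, $|v|\le x_N^\beta$ and
\begin{equation}\label{whit}
\mu(B_{x_N/2}(x))\le Cx_N^{N-2m+\beta}\qquad\forall x\in\R^N_+ .
\end{equation}
Condition \eqref{H} at the point $\be$ shows that $v\not\equiv0$.

Using \eqref{whit} on a Whitney covering of $\R^N_+$, we find
\begin{equation}\label{Pmu}
x_NP\mu(x)\le Cx_N^m\int_{\R^N_+}\frac{y_N^{-1/4}\,dy}{|x-\bar y|^N}=Cx_N^m\int_0^\infty\frac{y_N^{-1/4}\,dy_N}{x_N+y_N}=Cx_N^\beta .
\end{equation}
By Lemma~\ref{basic} a), we may apply Lemma~\ref{linear} to $v-G\mu$. Thus $v=G\mu$. In particular $\mu\ne0$, $v>0$ a.e., and $P\mu$ is positive and continuous in $\R^N_+$. Passing to the limit in \eqref{H} and using Lemma~\ref{basic} a) again, we get
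\begin{equation}\label{harn}
v_j(x)\le C_1K\,x_NP\mu(x)+o(1),
\end{equation}
uniformly on compact subsets of $\R^N_+$.

We also need the following fact:
\begin{equation}\label{small}
\text{for each $\theta>0$ there is $t>0$ such that $F_j(t)\le\theta$ for all large $j$.}
\end{equation}
Indeed, since $\beta<2m$, \eqref{whit} provides a closed ball $B\subset\R^N_+$ with $\mu(B)<\theta|B|/2$. Choose $t>0$ so that $v>2t$ on three quarters of $B$. For large $j$ we have $v_j>t$ on half of $B$ and $\mu_j(B)<\theta|B|/2$. This gives \eqref{small}.

Taking $\theta=1$ and recalling that $v_j\le d_j^{\,\beta}$, we see that $\mu\le dx$ in a strip along $\pa\R^N_+$. Together with \eqref{whit}, this implies
\begin{equation}\label{growth}
\mu(B_r^+)\le Cr^N\qquad\forall r\ge1 .
\end{equation}

\step{2} Fix
\[
q=N+m+1,\qquad\eps=\min\Big\{\frac12,\frac{c_0}{8qNC_1K}\Big\}.
\]
We claim that for every unit vector $\xi$ with $|\xi-\be|\le\eps/4$, every $l>0$ and every nonnegative $\varphi\in C_0^\infty(\R^N_+)$,
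\begin{equation}\label{mono}
\int\varphi(x)\,d\mu(x)\le\int\varphi(x-l\xi)\,d\mu(x).
\end{equation}

Take parameters $R>1$, $\varrho\ge12R/\eps$ and $\theta>0$, and let $t$ be given by \eqref{small}. Put
\[
D_R=\{x\in\R^N_+:|x|\le6R/\eps\},\qquad\tilde\mu_j=\big(F_j(v_j)-F_j(t)\big)^+\mathbf 1_{\Omega_j\cap B_\varrho}.
\]
Because $v_j\le d_j^{\,\beta}$, for large $j$ the sets $\{v_j>t\}\cap B_\varrho$ lie in a fixed compact subset $Z$ of $\R^N_+$. Along a further subsequence $\tilde\mu_j\rightharpoonup\tilde\mu$, where $0\le\tilde\mu\le\mu$, and $\mu-\tilde\mu\le\theta\,dx$ in $B_\varrho^+$.

Let $h_j=v_j-G\tilde\mu_j$. These functions are bounded in $L^1_{loc}$, and $0\le Lh_j\le\theta$ in $\Omega_j\cap B_\varrho^+$. Hence $h_j\to h:=G(\mu-\tilde\mu)\ge0$ in $C^1_{loc}(B_\varrho^+)$. By Lemma~\ref{basic} b),
\begin{equation}\label{err}
\mathcal E:=\sup_{D_R}\big(|\nabla h|+P(\mu-\tilde\mu)\big)\le C_\varrho\,\theta+C_R\int_{|y|\ge\varrho}y_N^m|y|^{-N}\,d\mu .
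\end{equation}
The last integral tends to $0$ as $\varrho\to\infty$, by \eqref{Pmu}. Using \eqref{harn}, we conclude that uniformly on $Z\cap D_R$, as $j\to\infty$,
\begin{equation}\label{three}
\begin{gathered}
P\tilde\mu_j\ge P\mu-\mathcal E-o(1),\qquad|\nabla h_j|\le\mathcal E+o(1),\\
G\tilde\mu_j\le C_1Kx_NP\mu+o(1).
\end{gathered}
\end{equation}

We now decompose $\tilde\mu_j$ into segments. For $\tau>t$ and $z\in\xi^\perp$, let $\mathcal I(\tau,z)$ be the family of connected components of $(z+\R\xi)\cap\{v_j>\tau\}\cap B_\varrho$. Define a measure $\nu$ on segments by
\[
\int\Psi(I)\,d\nu(I)=\int_t^\infty F_j'(\tau)\int_{\xi^\perp}\sum_{I\in\mathcal I(\tau,z)}\Psi(I)\,dz\,d\tau .
\]
There is no difficulty with measurability, since the endpoints of the component containing $x$ are semicontinuous in $(x,\tau)$. The layer cake formula gives
\begin{equation}\label{cake}
\int\Big(\int_I\phi\Big)d\nu(I)=\int\phi\,\tilde\mu_j\,dx .
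\end{equation}
We use the abbreviations
\[
[\phi]=\int\eta_I\Big(\int_I\phi\Big)d\nu(I),\qquad[\phi]'=\int\eta_I'\Big(\int_I\phi\Big)d\nu(I).
\]
By \eqref{loc}, they involve only the values of $\phi$ on $Z\cap D_R$. Also, $0\le\eta_I\le1$ and $0\le\eta_I'\le q$.

If $\eta_I>0$, then $\ov I\subset B_\varrho$, so $v_j$ takes the same value at both ends of $I$. Therefore
\[
[\xi\cdot\nabla v_j]=0 .
\]
Integrate the inequality of Lemma~\ref{pair} with respect to $\nu\otimes\nu$. Pairs of segments on the same line form a null set, as $N\ge2$. All integrals converge absolutely, by Lemma~\ref{basic} b) and because $\tilde\mu_j$ is bounded with compact support. We obtain
\[
[\xi\cdot\nabla G\tilde\mu_j]\ge c_0[P\tilde\mu_j]-N\eps[G\tilde\mu_j]' .
\]
Since $v_j=G\tilde\mu_j+h_j$, it follows that
\[
c_0[P\tilde\mu_j]\le N\eps[G\tilde\mu_j]'+[\,|\nabla h_j|\,].
\]
By \eqref{growth}, $\limsup_j\int_{D_R}\tilde\mu_j\le CR^N$. Inserting \eqref{three}, we arrive at
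\[
c_0[P\mu]\le N\eps C_1K\,[x_NP\mu]'+CR^N\mathcal E+o(1).
\]
For $x\in I$, \eqref{loc} gives $\eta_I'\le4q\eta_I/x_N+qR^{-q}$. By \eqref{Pmu}, $x_NP\mu\le CR^m$ on $D_R$. Hence
\[
[x_NP\mu]'\le4q[P\mu]+CR^{N+m-q}+o(1).
\]
The quantity $[P\mu]$ is finite, and our choice of $\eps$ allows us to absorb it. Thus
\begin{equation}\label{key}
\limsup_{j\to\infty}\,[P\mu]\le CR^N\mathcal E+C/R,
\end{equation}
where $C$ does not depend on $R$, $\varrho$ or $\theta$.

To deduce \eqref{mono}, observe that if $x$ and $x+l\xi$ belong to the same component $I$ at level $\tau$, then this level contributes equally to $\tilde\mu_j(x)$ and $\tilde\mu_j(x+l\xi)$. Consequently
\[
\int\varphi(x)\big(\tilde\mu_j(x)-\tilde\mu_j(x+l\xi)\big)\,dx\le\int\Big(\int_I\varphi(x)\mathbf 1_{\{x+l\xi\notin I\}}\Big)d\nu(I).
\]
A segment that contributes to the right hand side contains a point $x\in\operatorname{supp}\varphi$ with $|x^+-x|\le l$ and $|x-x^-|\le2x_N$. So $S_I\le S_0$, where $S_0$ depends only on $\varphi$ and $l$. If $R\ge2S_0$, then $\eta_I\ge\frac12S_0^{-q}$ for these segments. Moreover $P\mu$ has a positive lower bound on $\operatorname{supp}\varphi$. The right hand side is therefore at most $C[P\mu]$, with $C$ independent of $j,R,\varrho,\theta$.

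Let $j\to\infty$, then $\theta\to0$, then $\varrho\to\infty$, and finally $R\to\infty$. By \eqref{key} and \eqref{err}, and since $0\le\mu-\tilde\mu\le\theta\,dx$ in $B_\varrho^+$, we obtain \eqref{mono}.

\step{3} Average \eqref{mono} over all vectors $l\xi\in B_{\eps T/10}(T\be)$, with $T$ large. By \eqref{whit},
\[
\int\varphi\,d\mu\le CT^{-N}\|\varphi\|_{L^1}\,\mu(B_{T/2}(T\be))\le CT^{\beta-2m}\|\varphi\|_{L^1}.
\]
Letting $T\to\infty$ gives $\mu=0$, contrary to Step 1. This proves \eqref{decay}.

\step{4} Normalize $\|u\|_{L^1}=1$. By \eqref{decay}, \eqref{mass} and a Whitney covering of $\Omega$,
\begin{equation}\label{energy}
\int_\Omega uLu\le C\int_\Omega d^{\,\beta}f(u)\le C\int_\Omega d^{\,2\beta-2m}\le C .
\end{equation}
We claim that $\|u^+\|_{L^1}\ge c>0$, with $c=c(m,\Omega,K)$. Otherwise, by \eqref{energy}, a sequence of such solutions converges weakly in $H_0^m(\Omega)$ and strongly in $L^1$ to a function $w\le0$, with $\|w\|_{L^1}=1$ and $Lw\ge0$ in the sense of distributions. The function $-w$ is a limit in $H^m_0(\Omega)$ of nonnegative test functions: cut off near $\pa\Omega$, using Hardy's inequality, and then mollify. Hence $\langle Lw,w\rangle\le0$ and $w=0$, a contradiction.

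By the claim and \eqref{decay}, there is $t_0=t_0(m,\Omega,K)>0$ such that $|\{u>t_0\}|\ge t_0$. Again by \eqref{decay}, this set is disjoint from $\Omega_\delta$ for some $\delta=\delta(m,\Omega,K)>0$. Now \eqref{energy} yields $f(t_0)\le C$. Since $u\le t_0$ in $\Omega_\delta$ and $f$ is nondecreasing, $f(u)\le C$ in $\Omega_\delta$. Together with \eqref{decay} and the claim, this proves Theorem~\ref{t3}.\qed

\section{Proof of Theorem~\ref{t1}}\label{s-int}

It remains to verify \eqref{H} for stable solutions. We prove

\begin{pro}\label{interior}
Let $N<N_m$. There are $\sigma\in(0,1)$ and $C$, depending only on $m$ and $N$, such that every $u\in C^{2m}(\ov B_1)$ which solves $Lu=f(u)$ and is stable in $B_1$ satisfies
\[
\|u\|_{C^\sigma(B_{1/2})}\le C\|u\|_{L^1(B_1)} .
\]
\end{pro}

Adding variables on which $u$ does not depend preserves the equation. It also preserves stability, by Plancherel's theorem. Since $N_m>2m+1$, we may therefore assume that $2m<N<N_m$.

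Recall that $a=(N-2m)/2$. If $Y$ is a spherical harmonic of degree $\ell$, then
\[
L(r^sY)=\Pi_\ell(s)\,r^{s-2m}Y,\qquad\Pi_\ell(s)=\prod_{k=0}^{m-1}\big((\ell+a+2k)^2-(a+s)^2\big).
\]
Put $H_\ell(\tau)=\Pi_\ell(-a+i\tau)=\prod_k\big((\ell+a+2k)^2+\tau^2\big)$. The condition on the dimension enters only through the next lemma.

\begin{lem}\label{symbol}
There are $\sigma\in(0,\frac12)$ and $c>0$ such that for all integers $\ell\ge0$ and all $s=\sigma+i\tau$, $\tau\in\R$,
\[
|s-2m|^2-\frac{|s|^2H_\ell(\tau)^2}{|\Pi_\ell(s)|^2}\ge c .
\]
\end{lem}

\begin{proof}
Let $b=a+\sigma$, $T=\tau^2$ and $B=4T/b^2$. Then $|\Pi_\ell(s)|^2/H_\ell(\tau)^2=\prod_{k=0}^{m-1}\phi_k$, where
\[
\phi_k=(1-y)^2+By^2,\qquad y=\frac{b^2}{(\ell+a+2k)^2+T}.
\]

\step{1} We bound the factors from below. First we show that
\begin{equation}\label{zero}
|s|^2/\phi_0\le T+\gamma_0,\qquad\gamma_0=a^2/4+C\sigma,
\end{equation}
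with $C=C(a)$. Minimizing in $y$ gives $\phi_0\ge T/(T+b^2/4)$, which implies \eqref{zero} when $T\ge\sigma$. Let $T\le\sigma$. If $\ell=0$, then $|s|^2/\phi_0=(a^2+T)^2/|2a+s|^2\le(a^2+\sigma)^2/(4a^2)$. If $\ell\ge1$, then $\phi_0\ge(1-b^2/(a+1)^2)^2$ and $|s|^2\le2\sigma$. So \eqref{zero} holds in all cases.

For $k\ge1$ we have $y\le y_k:=b^2/(a+2k)^2<1$. Let $e_k=(2-y_k)/y_k$. The inequality $XY\le\frac14(X+Y)^2$ gives
\[
(1-\phi_k)(B+e_k)=(2-y-By)\cdot y(B+e_k)\le\tfrac14\big(2+(e_k-1)y\big)^2\le(2-y_k)^2 .
\]
Since $(2-y_k)^2=e_k\big(1-(1-y_k)^2\big)$, we deduce that
\begin{equation}\label{moeb}
\phi_k\ge\frac{T+(1-y_k)^2\gamma}{T+\gamma}\qquad\text{for }\gamma=\gamma_k:=\frac{b^2e_k}4=\frac{2(a+2k)^2-b^2}4 .
\end{equation}
The right hand side is nonincreasing in $\gamma$, so \eqref{moeb} holds for all $\gamma\ge\gamma_k$.

Define $\Gamma_0=\gamma_0$ and $\Gamma_k=\max\{\gamma_k,\Gamma_{k-1}(1-y_k)^{-2}\}$. Then $\phi_k\ge(T+\Gamma_{k-1})/(T+\Gamma_k)$, and the product telescopes:
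\[
\frac{|s|^2H_\ell(\tau)^2}{|\Pi_\ell(s)|^2}\le T+\Gamma_{m-1}.
\]
Now $|s-2m|^2=T+(2m-\sigma)^2$, and $\Gamma_{m-1}$ is a continuous function of $\sigma$ that does not depend on $\ell$ or $\tau$. It therefore suffices to prove that $\Gamma_{m-1}<4m^2$ when $\sigma=0$.

\step{2} Let $\sigma=0$. Then
\[
\Gamma_{m-1}=\max_{0\le j\le m-1}M_j,\qquad M_j=\gamma_j\prod_{k=j+1}^{m-1}(1-y_k)^{-2}.
\]
We claim that the maximum is attained at $j=0$ or at $j=m-1$. The difference $M_j-M_{j-1}$ has the sign of $\gamma_j(1-y_j)^2-\gamma_{j-1}=\psi(a+2j)$, where
\[
\psi(t)=2(t-1)-\frac{a^2}4\Big(2-\frac{a^2}{t^2}\Big)^2,\qquad\psi'(t)=2-a\Big(\frac at\Big)^3\Big(2-\frac{a^2}{t^2}\Big).
\]
The function $z^3(2-z^2)$ increases on $[0,1]$, so $\psi$ is convex on $[a,\infty)$. Recall that $2a$ is an integer. If $a\le4$, then for $t\ge a+2$ we have $a/t\le\frac23$ and $\psi'(t)\ge2-\frac{448}{243}>0$. If $a\ge\frac92$, then
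\[
\psi(a+2)=2a+2-\Big(\frac a2+\frac{2a(a+1)}{(a+2)^2}\Big)^2\le2a+2-\Big(\frac a2+\frac98\Big)^2<0 .
\]
In both cases, once $\psi$ is positive at a point of $[a+2,\infty)$ it remains positive. This proves the claim.

\step{3} By \eqref{ratio}, $M_0=4m^2(H_N/\Lambda_N)^2<4m^2$. This settles the case $m=1$.

For $m\ge2$ we first show that $a\le\frac m2+3$. If $m=2$, this is the condition $N\le12$. If $m\ge3$, we keep two factors of the product in \eqref{ratio} and use $1-y_1\le4/(a+3)$ and $1-y_2\le8/(a+6)$. This gives $128m>a(a+3)(a+6)$. On the other hand,
\[
a(a+3)(a+6)-128(2a-7)=\big(a-\tfrac{32}5\big)^2\big(a+\tfrac{109}5\big)+\tfrac2{25}a+\tfrac{384}{125}>0 .
\]
So $2a<m+7$, that is, $2a\le m+6$. Consequently
\[
4M_{m-1}=a^2+8a(m-1)+8(m-1)^2\le\tfrac{49}4m^2+7m-7<16m^2 .\qedhere
\]
\end{proof}

Fix $\sigma$ as in Lemma~\ref{symbol}, and put $b=a+\sigma$ and $\omega(x)=|x|^{-b}$. Let $E(x)=c_{N,m}|x|^{-2a}$ be the fundamental solution of $L$, and write $\mathcal D=x\cdot\nabla$. For $\mu\in C^1_0(\R^N)$ and a weight $\eta$, define
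\[
Q_\eta(\mu)=\int\eta\mathcal D\mu\;E*(\eta\mathcal D\mu)-\int\eta^2\,\mathcal D\mu\;\mathcal D(E*\mu).
\]

\begin{lem}\label{coercive}
There is $c=c(m,N)>0$ such that $Q_\omega(\mu)\ge c\int\omega\mu\;E*(\omega\mu)$ for all $\mu\in C_0^1(\R^N)$.
\end{lem}

\begin{proof}
Expand $r^{2m-\sigma}\mu$ in an orthonormal basis of spherical harmonics $Y$ and take the unitary Fourier transform in $\log r$. Call the coefficients $\hat\mu_Y(\tau)$, let $\ell$ be the degree of $Y$, and let $s=\sigma+i\tau$. The function $r^{2m-\sigma}\mathcal D\mu$ has coefficients $(s-2m)\hat\mu_Y$.

The function $W=\mathcal D(E*\mu)$ is $O(r)$ at the origin and $O(r^{-2a})$ at infinity, so $r^{-\sigma}W$ is square integrable for $dr/r$ on $(0,\infty)\times S^{N-1}$. Since $LW=(\mathcal D+2m)\mu$, the coefficients of $r^{-\sigma}W$ are $s\hat\mu_Y/\Pi_\ell(s)$. Note that $\Pi_\ell(s)\ne0$ because $0<\sigma<1$. In the same way, $r^aE*(\omega\mu)$ and $r^aE*(\omega\mathcal D\mu)$ are square integrable, with coefficients $\hat\mu_Y/H_\ell(\tau)$ and $(s-2m)\hat\mu_Y/H_\ell(\tau)$. By Plancherel's theorem,
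\begin{gather*}
Q_\omega(\mu)=\sum_Y\int_\R|s-2m|^2(1-\operatorname{Re}z)\frac{|\hat\mu_Y|^2}{H_\ell(\tau)}\,d\tau,\qquad z=\frac{sH_\ell(\tau)}{(s-2m)\Pi_\ell(s)},\\
\int\omega\mu\;E*(\omega\mu)=\sum_Y\int_\R\frac{|\hat\mu_Y|^2}{H_\ell(\tau)}\,d\tau .
\end{gather*}
Since $1-\operatorname{Re}z\ge\frac12(1-|z|^2)$, the result follows from Lemma~\ref{symbol}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{interior}]
In Steps 1 to 3 we assume that $u$ is a stable solution in $B_8$ with $|u|\le1$, and we prove that $\mu=f(u)$ satisfies
\begin{equation}\label{morrey}
\int_{B_r}\mu\le Cr^{N-2m+\sigma},\qquad0<r\le1 .
\end{equation}

\step{1} By \eqref{mass}, $\int_{B_r}\mu\le Cr^{2a}$ for $r\le7$. Since $\sigma<\frac12\le a$, both $b$ and $2b-1$ are less than $2a$. Hence
\begin{equation}\label{weights}
\int_{B_5}\big(1+|x|^{-b}+|x|^{1-2b}\big)\mu\le C .
\end{equation}
Let $\mu_1=\chi_1\mu$, where $\chi_1\in C_0^\infty(B_5)$, $0\le\chi_1\le1$ and $\chi_1=1$ in $B_4$. Then $h=u-E*\mu_1$ is polyharmonic in $B_4$ and bounded in $L^1(B_4)$, so all its derivatives are bounded in $B_3$. The same decomposition, with a cut-off supported in $B_7$ and equal to $1$ in $B_6$, shows that $E*\mu_1\le C$ in $B_5$. Thus
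\begin{equation}\label{selfenergy}
\iint E(x-y)\mu_1(x)\mu_1(y)\le C .
\end{equation}

\step{2} Let $\eta=\chi\omega$, where $\chi\in C_0^\infty(B_2)$ and $\chi=1$ in $B_1$. We show that $Q_\eta(\mu_1)\le C$. Put
\[
\psi=\eta\mathcal Du,\qquad\Psi=\eta\mathcal D\mu=f'(u)\psi,\qquad\varphi=\zeta\,E*\Psi,
\]
where $\zeta\in C_0^\infty(B_4)$ and $\zeta=1$ in $B_3$. Since $\Psi\in L^2$, the function $\varphi$ belongs to $H^{2m}$ and is admissible in \eqref{stab}. From $f'(u)(\varphi-\psi)^2\ge0$ and stability,
\[
2\int\Psi\varphi-\int\Psi\psi\le\int f'(u)\varphi^2\le\int\varphi L\varphi .
\]
On $B_4\setminus B_3$ all derivatives of $E*\Psi$ are bounded by $C\int_{B_2}|x|^{-b}\mu\le C$, as one sees by integrating $\mathcal D\mu$ by parts. Therefore $\int\varphi L\varphi\le\int\Psi\,E*\Psi+C$, and
\[
\int\Psi\,E*\Psi\le\int\eta^2\,\mathcal D\mu\,\mathcal Du+C .
\]
Finally $u=E*\mu_1+h$, and by \eqref{weights}
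\[
\Big|\int\eta^2\,\mathcal D\mu\,\mathcal Dh\Big|=\Big|\int\mu\operatorname{div}(x\,\eta^2\mathcal Dh)\Big|\le C\int_{B_2}|x|^{1-2b}\mu\le C .
\]
This proves that $Q_\eta(\mu_1)\le C$.

\step{3} We remove the cut-off $\chi$. Using $\mathcal D(E*\mu_1)=E*\mathcal D\mu_1+2m\,E*\mu_1$ and symmetrizing, we find
\begin{align*}
Q_\eta(\mu_1)-Q_\omega(\mu_1)={}&\frac12\iint E(x-y)\,\Theta(x,y)\,\mathcal D\mu_1(x)\,\mathcal D\mu_1(y)\\
&+2m\iint E(x-y)\,\vartheta(x)\,\mathcal D\mu_1(x)\,\mu_1(y),
\end{align*}
where
\[
\Theta=(\omega(x)-\omega(y))^2-(\eta(x)-\eta(y))^2,\qquad\vartheta=\omega^2-\eta^2 .
\]
The function $\vartheta$ is smooth and vanishes in $B_1$. The function $\Theta$ vanishes in $B_1\times B_1$. Near the diagonal it is smooth and vanishes to second order on the diagonal. For $x\in B_1$ it equals $\vartheta(y)-2\omega(x)(\omega-\eta)(y)$, and symmetrically for $y\in B_1$.

Integrate by parts in $x$ and $y$ in the first integral. The resulting kernel, which multiplies $\mu_1(x)\mu_1(y)$, is bounded on $B_5\times B_5$ by
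\[
C\big(E(x-y)+1+|x|^{-b}+|y|^{-b}\big).
\]
In the second integral, integrate by parts in $x$. The term containing $\nabla E$ symmetrizes to a multiple of $(\vartheta(x)x-\vartheta(y)y)\cdot\nabla E(x-y)$, so this kernel is bounded by $CE(x-y)$. Since $\mu_1\ge0$, \eqref{weights} and \eqref{selfenergy} give $Q_\omega(\mu_1)\le Q_\eta(\mu_1)+C\le C$.

By Lemma~\ref{coercive} and the positivity of $E$ and $\mu_1$, for $r\le1$,
\[
r^{-2a-2b}\Big(\int_{B_r}\mu\Big)^2\le C\int\omega\mu_1\;E*(\omega\mu_1)\le C .
\]
As $a+b=N-2m+\sigma$, this is \eqref{morrey}.

\step{4} Now let $u$ be stable in $B_1$. After scaling, \eqref{morrey} applies to small balls centered at any point of $B_{3/4}$. Write $u$ as the Riesz potential of a cut-off of $\mu$ plus a polyharmonic function. The usual dyadic estimate for potentials of measures satisfying \eqref{morrey} gives
\begin{equation}\label{supest}
\|u\|_{C^\sigma(B_{1/2})}\le C\|u\|_{L^\infty(B_1)} .
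\end{equation}
Let $x_0$ maximize $(1-|x|)^N|u(x)|$, and put $\rho=(1-|x_0|)/2$. Then $|u|\le2^N|u(x_0)|$ in $B_\rho(x_0)$. By \eqref{supest}, rescaled to this ball, $|u|\ge\frac12|u(x_0)|$ in $B_{c\rho}(x_0)$. Hence $\rho^N|u(x_0)|\le C\|u\|_{L^1(B_1)}$, which bounds $u$ in $B_{3/4}$ by $C\|u\|_{L^1(B_1)}$. One more application of \eqref{supest}, on smaller balls, ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Proposition~\ref{interior}, applied in $B_{d(x)/2}(x)$, gives \eqref{H} with $K=K(m,N)$. By Theorem~\ref{t3}, $u$ is bounded in $\Omega$, and $Lu$ is bounded in $\Omega_\delta$, by $C\|u^+\|_{L^1}$. Boundary $L^p$ estimates give the same bound for the $C^1$ norm of $u$ in $\Omega_{\delta/2}$. Proposition~\ref{interior} gives the $C^\sigma$ bound in the rest of $\Omega$.
\end{proof}

\section{The estimate fails in large dimensions}\label{s-sharp}

We prove Proposition~\ref{sharp}. Let $B$ be the unit ball and $N\ge N_m$, so that $\Lambda_N\le H_N$. We use Rellich's inequality
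\begin{equation}\label{rellich}
\langle L\varphi,\varphi\rangle>H_N\int_B\frac{\varphi^2}{|x|^{2m}}\qquad\forall\varphi\in H_0^m(B)\setminus\{0\}.
\end{equation}
It follows from the decomposition used in Lemma~\ref{coercive}, since $H_\ell(\tau)>H_0(0)=H_N$ for $(\ell,\tau)\ne(0,0)$.

Let $\chi$ be a smooth nonincreasing function, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. For $A>0$ set
\[
\mu(r)=A+2m\Lambda_N\int_r^1\chi(\rho)\rho^{-2m-1}\,d\rho .
\]
This function belongs to $L^{2N/(N+2m)}(B)$. Let $w\in H_0^m(B)$ solve $Lw=\mu$. Since $\mu-\Lambda_Nr^{-2m}$ is smooth on $\ov B$,
\[
w=-2m\log r+w_1+cA(1-r^2)^m,
\]
where $c>0$ and $w_1\in C^\infty(\ov B)$ is radial and independent of $A$. The derivative of $-2m\log r+w_1$ is $O((1-r)^{m-1})$ near $r=1$, and $w_1'=O(r)$. So we can fix $A$ large enough that $w'<0$ in $(0,1)$ and $-w'\ge2m/r$ in $(0,\frac12]$.

Define $f$ by $f(w(r))=\mu(r)$, and $f=A$ on $(-\infty,0]$. Then $f$ satisfies \eqref{hypf}, and $f'(w(r))=\mu'(r)/w'(r)\le\Lambda_Nr^{-2m}$. Since $w$ is decreasing, it follows that
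\begin{equation}\label{fprime}
f'(t)\le H_Nr^{-2m}\qquad\text{whenever }t\le w(r).
\end{equation}

Let $f_j(t)=A+\int_0^tf'(\tau)\chi(\tau/j)\,d\tau$. These functions are bounded and increase to $f$. The Green function of $B$ is positive \cite{GGS}. Hence monotone iteration from $0$ gives minimal classical solutions $u_j$ with nonlinearity $f_j$, and $0\le u_j\le u_{j+1}\le w$. They are bounded in $L^1(B)$, and they are stable by \eqref{fprime} and \eqref{rellich}.

Their limit $u\le w$ belongs to $H_0^m(B)$ and solves $Lu=f(u)$. By \eqref{fprime}, the difference $z=w-u\geq 0$ satisfies $\langle Lz,z\rangle\le H_N\int_Bz^2|x|^{-2m}$. So $z=0$ by \eqref{rellich}. As $w$ is unbounded, $\|u_j\|_{L^\infty}\to\infty$.\qed

\section{Proof of Theorem~\ref{t2} and Corollary~\ref{low}}\label{s-last}

\begin{proof}[Proof of Theorem~\ref{t2}]
If $\lambda=0$ then $u=0$. Let $\lambda>0$ and let $u$ be a stable solution. Taking $\varphi=u$ in the stability inequality and using the equation, we get
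\[
\int_\Omega\big(f'(u)u^2-f(u)u\big)\le0 .
\]
The integrand is nonnegative where $u\le0$. By convexity and superlinearity, $tf'(t)-f(t)\ge f'(t)-f(1)\to\infty$ as $t\to+\infty$. So the integrand is at least $u^+-C$, and $\|u^+\|_{L^1}\le C$ with $C$ independent of $\lambda$.

Theorem~\ref{t1} now bounds $u$ in $C^\sigma(\ov\Omega)$. Theorem~\ref{t3} bounds $\lambda f(u)$ near $\pa\Omega$, where $u$ vanishes, and so $\lambda f(0)\le C$. By Schauder estimates the set of pairs $(\lambda,u)$ is bounded in $\R\times C^{2m,\sigma}(\ov\Omega)$. Stability is preserved under uniform limits, so this set is compact in $\R\times C^{2m}(\ov\Omega)$. In particular $\lambda^*$ is finite and attained.

At a solution whose linearization has positive first eigenvalue, the implicit function theorem produces stable solutions for all nearby $\lambda$. Applied at $(0,0)$, this shows that $\lambda^*>0$. Applied at $(\lambda^*,u^*)$, it shows that the first eigenvalue there must be zero.
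\end{proof}

\begin{proof}[Proof of Corollary~\ref{low}]
When $N<2m$ the fundamental solution of $L$ is locally bounded. If $Lu=\mu\ge0$ in $B_1$, write $u$ as the potential of $\mu\mathbf 1_{B_{1/2}}$ plus a function that is polyharmonic in $B_{1/2}$. By \eqref{mass}, $|u(0)|\le C\|u\|_{L^1(B_1)}$. After scaling, every solution of \eqref{main} satisfies \eqref{H} with $K=K(m,N)$.

Theorem~\ref{t3} in $\Omega_\delta$, together with \eqref{mass} in the rest of $\Omega$, gives $\int_\Omega f(u)\le C\|u^+\|_{L^1}$. Since $f$ is nonnegative and superlinear, $\|u^+\|_{L^1}$ is bounded in terms of $f$, $m$ and $\Omega$. Theorem~\ref{t3} then bounds $\|u\|_{L^\infty}$.
\end{proof}

\end{document}
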